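# Partially Commutative Groups are Stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first-order theory of every finitely generated partially commutative (right-angled Artin) group is stable. More generally, a torsion-free group acting acylindrically on a hyperbolic Cayley graph is stable as soon as the structure induced on its generating set is stable. It follows that graph products of torsion-free stable groups are stable, and so are torsion-free groups hyperbolic relative to stable subgroups. The proof rests on a geometric criterion for a subgroup of an ultrapower to be elementary. It does not use quantifier elimination, and it contains a new proof of Sela's theorem that free and torsion-free hyperbolic groups are stable.

## 1. Introduction

A structure is *stable* if no first-order formula linearly orders arbitrarily long finite sequences of tuples. After the solution of Tarski's problem on the elementary equivalence of free groups [KM, S1], Sela proved that free groups and torsion-free hyperbolic groups are stable [S2]. His proof rests on the whole of his theory, from limit groups to quantifier elimination.

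Casals-Ruiz and Kazachkov [CK] carried out the first step of that theory for partially commutative groups. They embedded limit groups into graph towers, with a view to understanding the elementary theory. It is also known that the existential theory of a partially commutative group is decidable [DM], and that its elementary theory remembers the core of the defining graph [CKN]. For acylindrically hyperbolic groups there are results on limit groups [GH] and on formulas with few alternations of quantifiers [AF].

Stability concerns formulas of arbitrary complexity. Sela's preprint on free products [S3] yields it for the partially commutative groups built from $\mathbb Z$ by free and direct products. We know of no earlier proof in any other case, not even for the path on four vertices. The goal of this paper is to settle the general case.

Let $G$ be a group with a possibly infinite generating set $\mathcal A=\mathcal A^{-1}$. A *structure on $\mathcal A$* is a many-sorted structure $\mathcal S$, with $\mathcal A$ as one of its sorts, in which the relation $a_1\cdots a_n=1$ is definable for every $n$. We write $(G,\mathcal S)$ for the structure consisting of $G$, $\mathcal S$ and the inclusion $\mathcal A\to G$.

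**Theorem 8.2.** *Let $G$ be a torsion-free group acting acylindrically on a hyperbolic Cayley graph $\mathrm{Cay}(G,\mathcal A)$, and let $\mathcal S$ be a structure on $\mathcal A$. If $\mathcal S$ is stable, then so is $(G,\mathcal S)$.*

**Corollary 8.3.** *A graph product of finitely many torsion-free stable groups is stable. In particular, every finitely generated partially commutative group is stable.*

**Corollary 8.4.** *A torsion-free group which is hyperbolic relative to finitely many stable subgroups is stable.*

When $\mathcal A$ is finite we recover Sela's theorem, which is not used in the proof.

We now describe the approach. An ultrapower $M$ of $G$ has an asymptotic cone at every infinite scale, and all these cones are real trees. Roughly speaking, we call a subgroup $K\le M$ *closed* if, at every scale, only elements of $K$ make the subtree spanned by $K$ overlap itself. The central result, Theorem 7.2, says that a closed subgroup with dense orbits in these subtrees is elementary. Isomorphisms between such subgroups therefore preserve types, and stability follows by counting.

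To prove Theorem 7.2, we embed $M$ into an ultrapower of a completion of $K$ in such a way that the image again satisfies the hypotheses. This reproduces the original situation with one quantifier fewer, as in Keisler's sandwich construction.

Several ingredients are borrowed. We use the shortening argument of Rips and Sela [RS], approximations of real trees [G1, H], and Lyndon's completion [MR]. The triangle count in Section 6 goes back to Dunwoody and Delzant, see [DP]. Our generic elements and twists are versions of the words of Merzlyakov and of the test sequences of [KM, S1].

### Organization of the paper

Sections 2 and 3 contain preliminaries. In Section 4 we introduce closed subgroups, and in Section 5 we study the action at a single scale. In Section 6 we solve systems of equations in closed subgroups. Section 7 proves the criterion for elementary subgroups, and Section 8 proves stability.

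## 2. Partially commutative groups and graph products

Let $G$ be a graph product of non-trivial groups over a finite graph with at least two vertices. For a set $U$ of vertices, $G_U$ denotes the corresponding canonical parabolic subgroup. Let $\mathcal A$ be the union of the proper canonical parabolic subgroups.

By [BR], $\mathrm{Cay}(G,\mathcal A)$ is hyperbolic and $G$ acts on it acylindrically. This is stated there for finitely generated vertex groups, and the general case follows. Indeed, a failure would involve only countably many elements, countable groups embed into finitely generated ones, and inclusions of vertex groups preserve $\mathcal A$-length.

**Lemma 2.1.** *The relations $a_1\cdots a_n=1$ on $\mathcal A$ are definable in the structure formed by the proper canonical parabolic subgroups and the inclusions between them.*

*Proof.* Consider the following moves on words in $\mathcal A$: splitting a letter or merging two letters inside a proper subgroup $G_U$, and interchanging two letters whose supports are disjoint and commute. It suffices to bring any word of length $n$ to a reduced product in a number of moves bounded in terms of $n$. A reduced product is trivial only if all its letters are.

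Suppose that $x=b_1\cdots b_m$ is a reduced product and that $a\in G_U$, with $G_U$ proper. Write $x=pu$, where $u$ is the largest suffix of $x$ lying in $G_U$. Then $b_i=p_iu_i$, where $p=p_1\cdots p_m$, $u=u_1\cdots u_m$, and $u_i$ can be interchanged with $p_j$ for $i<j$. Boundedly many moves turn $b_1\cdots b_ma$ into the reduced product $p_1\cdots p_m(ua)$. The result follows by induction. ∎

## 3. Models and their asymptotic cones

Until the proof of Theorem 8.2, $G$, $\mathcal A$ and $\mathcal S$ are as in that theorem, except that $\mathcal S$ need not be stable. We assume that the action is non-elementary, that the language is countable, and that every formula of $\mathcal S$ has been named by a relation symbol.

Write $|g|$ for word length and $\ell(g)$ for stable translation length. We use the following standard consequences of acylindricity, see [Bo, DGO, O2]. All constants are uniform.

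* **(A1)** Every $g\neq1$ is elliptic or loxodromic. If $g$ is loxodromic, then $\ell(g)$ is bounded away from $0$, and the centraliser $E(g)$ is infinite cyclic and malnormal.
* **(A2)** For $g\ne1$ we have $d(x,gx)=2d(x,\mathrm{Ax}\,g)+\ell(g)+O(1)$. Here $\mathrm{Ax}\,g$ is a quasi-axis depending only on $E(g)$ if $g$ is loxodromic, and a uniformly bounded set if $g$ is elliptic.
* **(A3)** The axes of non-commuting loxodromic elements $u,v$ fellow travel for length $O(\ell(u)+\ell(v))$.

If (A2) failed, many powers of $g$ would almost fix two distant points. If (A3) failed, many commutators $[u,v^i]$ would do so. From now on, a *centraliser* means a subgroup $E(g)$ with $g$ loxodromic. It *meets* a subgroup $K$ if $E\cap K\ne1$.

A *model* is an $\aleph_1$-saturated elementary extension of the superstructure over $(G,\mathcal S,\mathbb R)$. We denote the extensions of $G,\mathcal S,\mathbb Z,\mathbb R$ by $M,\mathcal S^*,\mathbb Z^*,\mathbb R^*$. Sets definable in the model are called *internal*. A centraliser in $M$ has the form $E=\{e^p:p\in\mathbb Z^*\}$, and we call $e$ a *generator* of $E$.

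An *extension* $\widetilde M$ of $M$ is an elementary extension of the model with all its subsets named. We take it so that it and all its reducts are sufficiently saturated and homogeneous. The extension of a subset $Z$ is denoted by $\widetilde Z$.

The symbols $O$, $\ll$ and $\asymp$ refer to standard constants. A *cut* is a convex subgroup $\sigma\le\mathbb R^*$ containing $1$. For $K\le M$ put $K_\sigma=\{k\in K:|k|\in\sigma\}$. In particular, we have the subgroup $M_0$ of elements of finite length and, for every infinite $r$, the subgroups
$$N=M_{\le r}=\{g:|g|=O(r)\},\qquad D=M_{<r}=\{g:|g|\ll r\}.$$
The asymptotic cone $T=T_r=N/D$ is a real tree with base point $o$. Put $\|g\|=d(o,go)$. Two subtrees *overlap* if their intersection contains an arc.

By (A2), a non-trivial $g\in N$ fixes an arc if and only if it is loxodromic and $\ell(g)\ll r$. Its fixed set is then a line, the *periodic line* of $E(g)$. By (A3), the lines of distinct centralisers do not overlap.

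The stabiliser $E\cap N$ of a periodic line acts on it transitively by translations. Every translation is realised by a divisible element, so $E\cap N$ is the direct product of the pointwise stabiliser and a copy of $\mathbb R$.

**Lemma 3.1.** *Let $I,J$ be arcs of $T$. If $J$ lies in no periodic line, then only finitely many $g\in N$ satisfy $gI\supseteq J$.*

*Proof.* Suppose otherwise, and let $J_1$ be an interior subarc of $J$. Infinitely many of the translates $gI$ are in almost the same position. We obtain infinitely many elements that move $J_1$ along $J$ by a very small amount. By (A3) they lie in one centraliser. Its generator $e$ satisfies $\ell(e)\ll r$, because there are infinitely many of them. So every such $J_1$, and hence $J$, lies in a periodic line. ∎

## 4. Closed subgroups

For $K\le M$, let $Y_r(K)\subseteq T_r$ be the convex hull of $(K\cap N)o$. A *match* of $K$ is an element $g\in N$ such that $gY_r(K)$ overlaps $Y_r(K)$. The length of a tuple is one plus the maximal length of its entries.

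**Definition 4.1.** A subgroup $K\le M$ is *weakly closed* if the following hold.

* **(C0)** $K\cap M_0$ is generated by the sort $\mathcal A$ of a specified elementary substructure $\mathcal S_K\preceq\mathcal S^*$.
* **(C1)** For each finite tuple $\bar u$ in $K$ there is $k\in K$ with $|k|=O(|\bar u|)$ and $|k^{-1}\bar uk|\asymp\min_{g\in M}|g^{-1}\bar ug|$.
* **(C2)** If $E$ meets $K$, then $E\cap K$ is pure in $E$ and contains a generator of $E$.
* **(C3)** Let $r$ be infinite and let $g$ be a match. Then either $g\in K$, or $Y_r(K)\cap gY_r(K)$ lies in the periodic line of some $E$ meeting $K$ and $g\in EK$.

We call $K$ *closed* if, moreover, every match lies in $K$. We call $K$ *dense* if $(K\cap N)o$ is dense in $Y_r(K)$ for all $r$.

We identify $K$ with the substructure $(K,\mathcal S_K)$, taking $\mathcal S_K=\mathcal S^*$ when we say that $K$ contains $M_0$. These properties pass from $K$ to $K_\sigma$. In particular, $M_\sigma$ is closed.

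**Lemma 4.2.** *Suppose that $K$ satisfies (C0), contains all its matches, and has a point within $O(1+\ell(u))$ of $\mathrm{Ax}\,u$ for each $u\in K\setminus\{1\}$. Then $K$ is closed. If the periodic line of $E$ overlaps $Y_r(K)$, then $E\cap N\le K$.*

*Proof.* For the last statement, the elements of $E\cap N$ with small translation are matches, and they generate $E\cap N$.

Let $u\in K$ be loxodromic, conjugated so that $|u|\asymp\ell(u)$. If $\ell(u)$ is finite, the generator of $E(u)$ lies in $K$ by (C0). Otherwise every element of $E(u)$ of length $O(\ell(u))$ is a match. So $E(u)\cap K$ is a convex subgroup of $E(u)\cong\mathbb Z^*$, which gives (C2).

For (C1), let $g$ realise the minimum $\rho$ up to a finite factor. If all entries of $\bar u$ lie in one centraliser, take for $g$ the projection of $1$ to the axis. In every case $|g|=O(|\bar u|)$. Choose $k\in K$ within $O(\rho)$ of $\mathrm{Ax}\,u$, where $u\neq1$ is an entry. We are done unless $r=d(k,g)\gg\rho$. In that case, at scale $r$, the arc from $k$ to $g$ lies in the line of $E(u)$.

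If some entry $v$ is not in $E(u)$, this arc lies in $[k,vk]$. If all entries are in $E(u)$, then either $k$ is already as required, or $r\gg|\bar u|$ and the arc is $[k,1]$. So the last statement of the lemma lets us move $k$ to within $O(\rho)$ of $g$ by an element of $E(u)\cap K$. ∎

**Lemma 4.3.** *The group sort of an elementary submodel is weakly closed and dense in $M$. A weakly closed subgroup of $M$ is weakly closed in $\widetilde M$.*

*Proof.* For an elementary submodel $K$, only (C3) needs an argument. Suppose that $Y_r(K)\cap gY_r(K)$ lies in no periodic line. Then it contains an arc which remains non-periodic when slightly shortened, and which lies on the image under $g$ of a segment between points of $K$. The elements that move this segment close to both ends of the arc form a set definable in the submodel. This set is finite by Lemma 3.1, so $g\in K$.

Suppose instead that the intersection lies in the line of $E$. By (A3), both $E$ and $g^{-1}Eg$ are definable in the submodel. They are therefore conjugate in $K$, and $g\in EK$.

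For the second statement, apply the first to $M\preceq\widetilde M$. A match $g\notin M$ has the form $xg_0$ with $x\in\widetilde E$ and $g_0\in M$. Since $E\cap N$ is transitive on its line, we may assume that $x$ fixes the line. Then $g_0$ is a match in $M$, and (C3) in $M$ applies. ∎

**Lemma 4.4.** *Let $K$ be weakly closed.*

1. *If generators $e,e'\in K$ of centralisers are conjugate in $M$, then they are conjugate by an element of $K$ of length $O(|e|+|e'|)$.*
2. *If $g$ conjugates two non-commuting loxodromic elements of $K$ into $K$, then $g\in K$.*

*Proof.* By (C1) we may assume that both elements, or both pairs, have the least possible length $\rho$ up to a finite factor. The conjugator $g$ then has length $O(\rho)$. In (1) this is arranged by multiplying $g$ by a power of $e$.

If $\rho$ is finite, use (C0), noting that the conjugator in (2) is unique. Otherwise $Y_\rho(K)\cap gY_\rho(K)$ contains the axis of $e$, or the minimal subtree of the pair. Neither lies in a periodic line, so $g\in K$. ∎

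For a weakly closed $K$, let $K^+$ be generated by $K$ and all centralisers that meet $K$.

**Proposition 4.5.** *The group $K^+$ is obtained from $K$ by amalgamating, along $E\cap K$, one centraliser $E$ from each $K$-conjugacy class of centralisers meeting $K$. It is closed, it is dense if $K$ is, and $K^+\cap M_0=K\cap M_0$.*

*Every $g\in K^+$ is a product of elements of length $O(|g|)$ from $K$ and from centralisers meeting $K$. Every arc of $Y_r(K^+)$ is covered by finitely many $K^+$-translates of $Y_r(K)$ and of the lines of these centralisers.*

*Proof.* Let $\mathcal G$ be the bipartite graph whose vertices are the cosets $\gamma\in M/K$ and the centralisers $E$. Join $gK$ to $E$ if $g^{-1}Eg$ meets $K$. By Lemma 4.4, $\mathcal G$ has no cycles of length four, and $E$ is transitive on its neighbours. The stabiliser of the component of $K$ is $K^+$.

At scale $r$, associate with $E$ its line and with a coset $kK$, $k\in N$, the subtree $kY_r(K)$. By (C3):

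$(*)$ If the subtrees of two distinct vertices overlap, then the vertices are adjacent, or they are cosets with a common neighbour whose subtree contains the overlap.

Consider a path $\dots,E_i,\gamma_i,E_{i+1},\dots$ of one of three kinds. The first is a shortest cycle. Once cycles have been excluded, the second is the geodesic from $K$ to $gK$, and the third is the axis of an element $g$. For the second kind we add the points $1$ and $g$ at the ends and treat them like axes. For the third kind we make all choices $g$-equivariantly.

Let $e_i$ generate $E_i$, and put
$$\rho_i=d(\mathrm{Ax}\,e_i,\mathrm{Ax}\,e_{i+1})+\ell(e_i)+\ell(e_{i+1}).$$
By (C1) choose $k_i\in\gamma_i$ within $O(\rho_i)$ of both axes. At the ends take $1$ and $g$. Let $r$ be the maximum of all $\rho_i$ and $d(k_{i-1},k_i)$, and translate so that the $k_i$ lie in $N$.

By Lemma 4.4(1), $k_i=x_ik_{i-1}k$, where $x_i\in E_i$, $k\in K$, and both have length $O(r)$. Since $\gamma_{i-1}\ne\gamma_i$, the element $x_i$ is a non-standard power of $e_i$. Hence $\ell(e_i)\ll r$, and $E_i$ has a periodic line $L_i$ in $T_r$.

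Join the bridges between consecutive lines by segments of the lines. The $i$-th bridge lies in $k_iY_r(K)$, and it overlaps neither $L_i$ nor $L_{i+1}$. By $(*)$, an overlap between two of these arcs would give a cycle in $\mathcal G$, and for the first kind of path a shorter one. So the resulting path in $T_r$ does not backtrack.

This path is not a point. If it were, all $\rho_i$ would be $\ll r$ and all $k_io$ would equal that point, contrary to the choice of $r$.

Thus $\mathcal G$ has no cycles, and Bass–Serre theory gives the amalgam. Paths of the second kind give $|g|\asymp r$, together with the statements on products, arcs, density and $M_0$. By $(*)$, a match of $K^+$ preserves the component of $K$, so it lies in $K^+$. Paths of the third kind give $\ell(g)\asymp r$, so Lemma 4.2 applies. ∎

**Proposition 4.6.** *Let $B$ and $V$ be closed, with $B_\sigma\le V\le M_\sigma$. Then $\langle B,V\rangle=B*_{B_\sigma}V$. This group is closed, its intersection with $M_\sigma$ is $V$, and it is dense if $B$ and $V$ are. For $r\notin\sigma$, its subtree is covered by translates of $Y_r(B)$.*

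*Proof.* Let $h=v_0b_1v_1\cdots b_nv_n$, with $b_i\in B\setminus B_\sigma$ and $v_i\in V\setminus B$. We show by induction on $n$ that $h\notin B$, and that the word does not backtrack at the scale $r=\max|b_i|$.

A backtrack between consecutive syllables of scale $r$ would make the shorter word between them a match of $B$. If $h$ were in $B$, the word preceding the first syllable of scale $r$ would be a match. Both contradict the induction hypothesis.

This gives the amalgam and the covering, and the covering shows that all matches lie in $\langle B,V\rangle$. A cyclically reduced word with $n\ge1$ is hyperbolic in $T_r$, so Lemma 4.2 applies. ∎

For a weakly closed $K$, put $K^\sharp=\langle K^+,M_0\rangle$, and let $\widehat K$ be the union of $K^\sharp\le K^{\sharp\sharp}\le\cdots$. Then $\widehat K$ is *full*: it is closed, and it contains $M_0$ and every centraliser that it meets. It is dense if $K$ is.

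Elements $t_1,\dots,t_m\in N\setminus D$ are *generic* if $g[o,t_io]$ overlaps $[o,t_jo]$ only when $i=j$ and $g=1$. Their segments then overlap no periodic line. They are *generic over $K$* if, in addition, no translate of these segments overlaps $Y_r(K)$.

**Lemma 4.7.** *Generic elements with any prescribed $\|t_i\|>0$ exist in $M$. If $B$ is full, they exist in $\widetilde B$ and can be taken generic over $B$. If $\bar t$ is generic over a closed group $K$, then $\langle K,\bar t\rangle=K*F(\bar t)$ is closed.*

*Proof.* Take non-commuting loxodromic elements $a,b\in G$, and consider products $a^{p_1}b^{q_1}\cdots a^{p_n}b^{q_n}$. Choose the factors to have small, positive and pairwise distinct lengths in $T_r$. We may also avoid the countably many lengths of maximal periodic subarcs of finitely many given segments.

An overlap that contains several factors must take each interior factor to itself. An element that preserves two periodic lines is trivial. The first two statements now follow by saturation.

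Reduced words in $(K\cap N)*F(\bar t)$ do not backtrack, so this group is closed by Lemma 4.2. Apply Proposition 4.6. ∎

## 5. The action at a single scale

Fix an infinite $r$. Following [G2], a subtree is *indecomposable* if, for any two of its arcs $I,J$, the arc $J$ is covered by a finite chain of translates of $I$ in which consecutive terms overlap. If such a subtree overlaps a member of an invariant family of non-overlapping subtrees, then it is contained in that member.

A *surface subtree* of $T$ is the minimal subtree of a subgroup $\Sigma\le N$ whose action is dual to an arational measured foliation on a compact surface with fundamental group $\Sigma$. It is indecomposable, so it overlaps no periodic line.

We use the following known results.

* **(R1)** [G2, Theorem 5.1]. Let a group be finitely generated and freely indecomposable relative to finitely many elliptic subgroups. A non-trivial minimal action of it with trivial arc stabilisers is a graph of actions. Its non-degenerate vertex actions are dual to arational foliations on 2-orbifolds, or are actions on lines with dense orbits. Inside $T$ these are surface subtrees and periodic lines.
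* **(R2)** [LP], [G2, Proposition 1.25]. Let a finitely presented group $Q$ act on a real tree. There is a geometric $Q$-tree with a morphism to it, to which a prescribed finite subtree lifts isometrically, compatibly with a given finite generating set. The geometric tree is a finite graph of actions whose vertex trees are indecomposable or are arcs without interior branch points.
* **(R3)** [H, Theorem 1 and §5]. Let a countable group $P_1*\dots*P_k*F_n$ act minimally on a real tree, with trivial arc stabilisers and with each $P_i$ elliptic. The tree is a limit of simplicial trees that map to it equivariantly by $1$-Lipschitz maps. These have trivial edge stabilisers, and their non-trivial vertex stabilisers are the conjugates of the $P_i$.
* **(R4)** [RS, Proposition 5.2]. Given a point of a surface subtree, a finite subset of $\Sigma$ and $\varepsilon>0$, some automorphism of $\Sigma$ takes this subset to elements that move the point by less than $\varepsilon$. It acts by conjugation on each boundary subgroup.
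* **(R5)** [EGPS], [P]. A measured lamination without one-sided closed leaves is a limit of weighted two-sided geodesic multicurves. The dual trees converge in the equivariant Gromov–Hausdorff topology.

**Lemma 5.1.** *Overlapping surface subtrees are equal, and their groups are commensurable. The stabiliser in $N$ of a surface subtree acts on it as a surface group.*

*Proof.* Let $Z_1,Z_2$, with groups $\Sigma_1,\Sigma_2$, share an arc $I$. The minimal subtree of $R=\langle\Sigma_1,\Sigma_2\rangle$ is indecomposable and has trivial arc stabilisers.

Suppose that $R$ splits freely relative to the boundary subgroups of the $\Sigma_i$. Both $\Sigma_i$ are elliptic in the splitting, so $R=\Sigma_1*\Sigma_2$. We use polynomial growth of orbits, as in [GLP]. By indecomposability, there is a finite subset of $\Sigma_i\setminus\{1\}$ such that all but finitely many points of $I$ have a neighbourhood mapped into $I$ by two of its elements.

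Alternating between the factors, we get $2^n$ distinct elements that map a neighbourhood of a generic point into $I$. Each has the form $x\mapsto\pm x+c$ there, and only polynomially many $c$ occur. So a non-trivial element fixes an arc, which is a contradiction.

By (R1), $R$ acts as a surface group. A non-cyclic finitely generated subgroup of infinite index in $R$ splits freely relative to its peripheral elements. Hence each $\Sigma_i$ has finite index, and $Z_1=Z_2$.

By Euler characteristic, there is a largest surface group $\Sigma$ with this subtree. An element $g$ that preserves the subtree normalises $\Sigma$. So (R1) applies to $\langle\Sigma,g\rangle$, and $g\in\Sigma$. ∎

Fix a closed subgroup $B\ge M_0$. The *pieces* of $T$ are the closures of the following subtrees:

* the translates of $Y_r(B)$, if it is non-degenerate, which we call *$B$-pieces*;
* the periodic lines and surface subtrees that lie in no $B$-piece.

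Distinct pieces do not overlap. A point in the closure of $Y_r(B)$ with non-trivial stabiliser in $B$ lies in $(B\cap N)o$, by (C1) and Lemma 4.2.

Let $H$ consist of the $h\in N$ for which $[o,ho]$ is covered by finitely many pieces, together with $D$. It is a subgroup, and $Ho$ is a subtree. So $H$ contains its matches and is closed by Lemma 4.2.

We define homomorphisms on $H$ as follows. Call $g\in N$ a *frame* at $go$. Fix a homomorphism $j:D\to\Pi$. A *cocycle* on a piece is a $\Pi$-valued function on pairs of its frames which is invariant under the stabiliser of the piece and satisfies
$$\kappa(g,g')\kappa(g',g'')=\kappa(g,g''),\qquad \kappa(g,gd)=j(d)\quad(d\in D).$$
Choose a cocycle for each orbit of pieces. Multiplying along $[o,ho]$, from the frame $1$ to the frame $h$, gives a homomorphism $H\to\Pi$ that extends $j$.

If the basis elements $t_i$ of a free group $F$ are given positive lengths, then $H*F$ acts on the tree assembled from copies of $Ho$ and edges of these lengths. We use $\|\cdot\|$ for this tree as well.

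**Lemma 5.2.** *Let $X\subset N$ be finite and let $\varepsilon>0$. There are a finitely generated free group $F$, a homomorphism $\pi:H*F\to N$ that is the identity on $H$, and a map $\lambda:X\to H*F$, such that:*

1. *$\|\pi t_i\|\le\|t_i\|<\varepsilon$;*
2. *$\pi\lambda(x)=x$ and $\|\lambda x\|\le\|x\|+\varepsilon$ for $x\in X$;*
3. *$\lambda$ fixes $X\cap H$ and preserves the relations $xy=z$ in $X$.*

*Proof.* Enlarge $X$ so that each of its original elements in $H$ is a product, with partial products in $X$, of elements whose segments lie in single pieces. Let $Q$ be generated by $X$ subject to the relations $xy=z$. Apply (R2) to the hull of $o$ and $Xo$.

Mark the attaching points of the vertex trees and the orbit of the base point. Subdivide the arcs into short edges that embed into $T$ and are not inverted. We define a cocycle with values in $H*F$ on the frames at the marked points of each vertex tree $Z$.

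*Suppose that the image of $Z$ lies in a piece.* Put $\kappa(g,g')=g^{-1}g'\in H$.

*Suppose that $Z$ is any other edge.* Its stabiliser maps trivially to $N$, since its image is not periodic. For each orbit of such edges choose frames $g,g'$ at the ends, and a new letter $t$ whose length is that of the edge. Put $\kappa(g,g')=t$ and $\pi(t)=g^{-1}g'$.

*Otherwise $Z$ is indecomposable and its image overlaps no piece.* Let $R$ be generated by the image of the stabiliser of $Z$ and, for each orbit of marked points, one non-trivial element of $N$ that fixes the image of a representative. The minimal subtree of $R$ is covered by translates of the image of $Z$. So it overlaps no piece and has trivial arc stabilisers.

The group $R$ is finitely generated relative to the stabilisers of the marked points. By (R1), its relative Grushko factors are elliptic, so (R3) applies. Marked points lift uniquely to the approximating simplicial trees. Their distances converge, since each distance is half the translation length of a product of two elliptic elements. Take a close approximation, and treat its subdivided edges as in the previous case.

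Multiplying the cocycles along geodesics gives a homomorphism $Q\to H*F$. Its restriction $\lambda$ to $X$ has the required properties. ∎

**Lemma 5.3.** *Let $B=M_0$. For finite $X\subset H$ and $\varepsilon>0$, some automorphism $\alpha$ of $H$ fixes $D$ pointwise and satisfies $\|\alpha x\|<\varepsilon$ for all $x\in X$.*

*Proof.* Let $\Sigma$ be the stabiliser of a piece. Let $\varphi$ be an automorphism of $\Sigma$ that acts on the stabiliser of each orbit representative $p$ as conjugation by some $\gamma_p\in\Sigma$. For frames $g$ at $p$, the formula $\Phi(\gamma g)=\varphi(\gamma)\gamma_pg$ defines a permutation of the frames of the piece. The cocycles $\Phi(g)^{-1}\Phi(g')$ define an automorphism of $H$, whose inverse is given by $\Phi^{-1}$.

For a line, let $\varphi$ contract the factor $\mathbb R$. For a surface, use (R4), including generators of the boundary subgroups in the finite set. Then $\gamma_pp$ is close to the given point whenever $p$ has non-trivial stabiliser. For other $p$, the element $\gamma_p$ is arbitrary, and we arrange the same by density of orbits. In this way each of the finitely many passages of the segments $[o,xo]$ through pieces becomes arbitrarily short. ∎

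**Lemma 5.4.** *There is a homomorphism from $H$ to the abstract amalgam $B*_{B\cap D}M$ which is a section of the evaluation map to $M$. It includes $B\cap N$ in the first factor and $D$ in the second.*

*Proof.* Write $[m]$ for elements of the second factor. On the closure of $Y_r(B)$, choose an equivariant map $\beta$ to $(B\cap N)/(B\cap D)$ that extends the obvious map on $(B\cap N)o$. This is possible because all other points have trivial stabiliser. Put
$$\kappa(g,g')=[g^{-1}b]\,(b^{-1}b')\,[b'^{-1}g'],\qquad b\in\beta(go),\ b'\in\beta(g'o).\tag{1}$$
On the other kinds of pieces put $\kappa(g,g')=[g^{-1}g']$. ∎

## 6. Systems of equations over closed subgroups

Let $\mathrm{Ell}(x)$ mean that $x$ is not loxodromic. A *positive formula* is an existentially quantified conjunction of equations and conditions $\mathrm{Ell}(w)$. A *system over $K$* is a finite set of equations and negated positive formulas with coefficients in $K$.

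**Theorem 6.1.** *Let $B\ge M_0$ be closed. A system over $B$ that has a solution in $M$ has a solution in $B$.*

We go through the proof twice. In the first pass, systems consist of equations only, and Lemma 6.3 is not needed. Every elliptic element is conjugate into $M_0$, so the first pass gives the following, in every model.

**(P)** If $K\ge M_0$ is closed, then a positive formula over $K$ that holds in $M$ holds in $K$.

The second pass uses (P). Note also that a homomorphism defined on such a group $K$ preserves $\mathrm{Ell}$ as soon as it does so on $M_0$, by (C1).

**Lemma 6.2.** *Theorem 6.1 holds for $B=M_\sigma$.*

*Proof.* The set of solutions is internal, so it has a shortest element $\bar x$, of length $r$. Suppose that $r\notin\sigma$, and form the pieces relative to $M_0$. By Lemma 5.2, $\lambda\bar x$ solves the equations in $H*F$.

Shorten the $H$-syllables of $\lambda\bar x$ by an automorphism $\alpha$ from Lemma 5.3, and replace the letters by very short generic elements $\bar t$. These are generic over $H$, since arcs in pieces have non-trivial self-overlaps. We obtain a shorter solution of the equations in the closed group $H*F(\bar t)$.

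This solution is sent to $\bar x$ by $\pi\alpha^{-1}$, which fixes $D$. By (P), it satisfies the negated formulas as well. This contradicts the choice of $\bar x$. ∎

A homomorphism defined on a pure subgroup of an abelian group extends to the whole group, once the target is replaced by a suitable elementary extension. We use this fact freely.

**Lemma 6.3.** *Let $B\ge M_0$ be closed. Let $\iota:M\to\widetilde{M_\sigma}$ be a homomorphism that fixes $B_\sigma$ and preserves negated positive formulas. Form $B^+$ in $\widetilde M$, and put $K=\langle B^+,\widetilde{M_\sigma}\rangle$.*

*Then $K$ is closed, and there is an $\mathrm{Ell}$-preserving homomorphism $f$ from $K$ to an extension of $M$ with $f|_B=\mathrm{id}$ and $f\iota=\mathrm{id}$. Consequently, $\iota$ preserves negated positive formulas with coefficients in $B$.*

*Proof.* By Lemma 4.3 and Propositions 4.5 and 4.6, $K$ is closed and is the amalgam of $B^+$ and $\widetilde{M_\sigma}$. By compactness, there is an $\mathrm{Ell}$-preserving homomorphism $f$ on $\widetilde{M_\sigma}$ with $f\iota=\mathrm{id}$.

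From each $B$-conjugacy class of centralisers meeting $B$, choose $E$ with a generator $e$ of minimal length up to a finite factor. If $e\in M_\sigma$, then $f(e)=e$. Otherwise $\widetilde E\cap\widetilde{M_\sigma}=1$. In both cases, $f$ and the identity define a homomorphism on the pure subgroup $(\widetilde E\cap\widetilde{M_\sigma})(E\cap B)$ of $\widetilde E$. Extend it to $\widetilde E$.

This defines a homomorphism on $B^+$ which is the identity on $B$. It agrees with $f$ on $B^+\cap\widetilde{M_\sigma}$, by Lemma 4.4(1) and the statement on products in Proposition 4.5. So $f$ extends to $K$. The last statement follows from (P). ∎

**Lemma 6.4.** *Let $B\ge M_0$ be closed. Suppose that a system over $B$ has a solution in $M$, and that its equations have coefficients in $B_\sigma$. Then it has a solution in $M_\sigma$.*

*Proof.* In the first pass this is Lemma 6.2. In the second pass, Lemma 6.2 and saturation give $\iota$ as in Lemma 6.3. It takes the given solution to a solution in $\widetilde{M_\sigma}$, so there is one in $M_\sigma$. ∎

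*Proof of Theorem 6.1.* By adding variables, write each equation as a cyclic word $x_1b_1\cdots x_jb_j$ with $j\le3$. Here $b_i\in B$, and the $x_i$ are variables or their inverses. Call the equation a *triangle* if $j=3$. We use lexicographic induction on the number of triangles and the number of variables.

*Step 1. Minimising the coefficients.* Form the graph whose vertices are the two ends of each variable. For each cyclic subword $xbx'$, join the end of $x$ to the beginning of $x'$ by an edge labelled $b$.

Changes of variables $x\mapsto bxb'$, with $b,b'\in B$, allow us to make the labels trivial on a maximal forest. They also allow us to conjugate the remaining labels of each component simultaneously. By (C1), we may therefore assume that the length $r$ of the tuple of labels is minimal, up to a finite factor, under all such changes.

If $r$ is finite, Lemma 6.4 gives a solution in $M_0\le B$. Assume that $r$ is infinite.

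*Step 2. Descending below scale $r$.* Lemma 6.4 gives a solution in $N$. By Lemmas 5.2 and 5.4, it lifts to a solution of the equations in $B*_{B\cap D}M$, where each letter $t$ is sent to $[\pi t]$.

Write the lift as a tuple of words in $B$ and in elements $\bar m$ of the second factor. The original equations follow from finitely many equations on $\bar m$ with coefficients in $B\cap D$. The negated formulas become negated formulas on $\bar m$ over $B$. By Lemma 6.4 we may take $\bar m$ in $D$. So the system has a solution in
$$\langle B,D\rangle=B*_{B\cap D}D.$$

*Step 3. Counting triangles.* If a variable takes a value in $B$, substitute this value and use induction. Otherwise write each value in normal form $b_0m_1b_1\cdots m_lb_l$, with $m_i\in D\setminus B$, and regard the $m_i$ as new variables.

Each equation describes a possibly degenerate tripod in the Bass–Serre tree. It follows from equations of length two, which pair the syllables along the legs, and at most one triangle. A triangle is needed only if the centre of the tripod is a vertex of type $D$. If the number of triangles drops, we are done by induction.

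Otherwise, at every corner of every equation, the two geodesics begin with the same edge. The change of variables that removes $b_0$ and $b_l$ from each value then puts all labels in $B\cap D$. This contradicts the minimality of $r$. ∎

## 7. Closed subgroups are elementary

**Proposition 7.1.** *Let $B\le M$ be full and dense. There is an embedding $\iota:M\to\widetilde B$ that fixes $B$ and whose image is weakly closed and dense in $\widetilde M$.*

*Proof.* At each scale, form the pieces relative to $B$. The *thin measure* of an arc is the measure of the set of its points that lie in no subarc contained in a piece.

We require $\iota$ to preserve all systems over $B$. At each infinite scale $r$ we also impose the following internal conditions.

* **(L)** For $x\in N$ and standard $\varepsilon>0$, we have $\big||\iota x|-|x|\big|\le\varepsilon r$.
* **(N)** Let $I\subseteq[o,xo]$ and $I'\subseteq[o,x'o]$ be oriented arcs of equal length. Suppose that $I$ has positive thin measure and that no element of $N$ takes $I'$ to $I$. By saturation, for some $\eta>0$ no element takes the ends of $I'$ to within $\eta$ of those of $I$. Fix such an $\eta$, smaller than a tenth of the thin measure. We require that no element takes the corresponding points of $[1,\iota x']$ to within $\eta r/10$ of those of $[1,\iota x]$.

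By saturation, the existence of $\iota$ follows from the next claim.

**Claim.** *Let $\sigma$ be a cut containing infinite scales $r_1\gg\dots\gg r_m$. Consider a system over $B_\sigma$ satisfied by a tuple $\bar x$, together with finitely many conditions (L) and (N) for its entries at these scales. All of these can be satisfied in $B_\sigma$.*

We use induction on $m$. The case $m=0$ is Theorem 6.1. Let $m\ge1$ and put $r=r_1$.

*Step 1. Reduction to $N$.* Apply Theorem 6.1 to the closed group $B_\sigma*_{B\cap N}N$, keeping fixed those entries of $\bar x$ that lie in $N$. Replacing the tuple by its $N$-syllables, we may assume that $\bar x$ lies in $N$ and that the equations have coefficients in $B\cap N$. Take $\lambda$ and $\pi$ from Lemma 5.2, with $\varepsilon$ very small.

By induction and saturation, there is an embedding $g\mapsto[g]$ of $M$ into $\widetilde{B\cap D}$. It fixes $B\cap D$, preserves negated positive formulas, and satisfies (L) and (N) at the scales $r_2,\dots,r_m$. Let $K$ and $f$ be given by Lemma 6.3. We construct a homomorphism $\mu:H*F\to\widetilde B$ which agrees with $[\,\cdot\,]$ on $D$ and almost preserves $\|\cdot\|$ on any prescribed finite set.

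*Step 2. Definition of $\mu$.* Send the letters to elements of $\widetilde B$ which have the same lengths and are generic over $B$. On $B$-pieces use formula (1). By density we can choose $\beta(p)o$ as close to $p$ as we wish.

If $e$ generates a centraliser of $M$, then $[e]$ is loxodromic and has a periodic line through $o$. Choose a homomorphism $a\mapsto y_e^a$ from $\mathbb R$ to $E([e])$ such that $y_e^a$ translates this line by $a$. Its image lies in $\widetilde B$, because $B$ is full. Make the choices so that
$$y_{geg^{-1}}^a=[g]\,y_e^a\,[g]^{-1},\qquad y_{e^{-1}}^a=y_e^{-a}.$$

On a piece that is the line of $e$, put $\kappa(g,g')=[g]^{-1}y_e^a[g']$, where $a$ is the signed distance from $go$ to $g'o$.

On a surface piece, (R5) gives the dual tree of a two-sided geodesic multicurve, together with an equivariant map $\vartheta$ from the piece to this tree which almost preserves finitely many prescribed distances. Orient the edges invariantly. Assign to each edge, equivariantly, a generator of the centraliser that contains its stabiliser. Put
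$$\kappa(g,g')=[g]^{-1}y_{e_1}^{a_1}\cdots y_{e_n}^{a_n}[g'].$$
Here the geodesic from $\vartheta(go)$ to $\vartheta(g'o)$ runs for signed length $a_i$ along an edge with generator $e_i$.

We do this for the finitely many relevant orbits of lines and surfaces, and put $\kappa(g,g')=[g^{-1}g']$ on the others. None of the generators $e$ used is conjugate into $B$, since its line or axis in $T$ lies in no $B$-piece.

*Step 3. Lengths.* For $h\in H$, the product telescopes to $\mu(h)=z_1\cdots z_n[h]$. Each $z_i$ is of the form $y_e^a$, or of the form $[b](b^{-1}b')[b']^{-1}$ with $b,b'$ in one coset of $B$. Omit the trivial factors. Since $B$ is weakly closed in $\widetilde M$, a backtrack between consecutive factors would give one of the following:

* two elements $[e_1]$ and $[e_2]$ commute;
* an element $[b^{-1}eb]$ commutes with a loxodromic element of $B$;
* an element $[b_1^{-1}b_2]$ lies in $B$, or in $\widetilde EB$ for some $E\le B$.

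Each of these is a positive formula over $B$, so by Lemma 6.3 it holds without the brackets. Then two distinct pieces overlap, or two distinct edges of a dual tree have commuting stabilisers. Both are impossible.

There is no backtracking at the letters either, since they are generic. So $\mu$ almost preserves the prescribed lengths, and $\mu\lambda$ satisfies (L).

*Step 4. The system.* The tuple $\mu\lambda\bar x$ satisfies the equations, because $\mu$ fixes $B\cap N$.

Let $e$ be a generator used in Step 2. By Lemma 6.3, $E([e])$ is not conjugate to a centraliser meeting $B$. So its line does not overlap $Y_r(K)$, and $E([e])\cap K$ fixes this line. Likewise, non-conjugate centralisers remain non-conjugate.

By Proposition 4.5, $f$ therefore extends to $K^+$ with $f(y_e^a)=1$. The elements $\mu(t_i)$ are generic over $K^+$, so we can extend further by $f(\mu t_i)=\pi t_i$. Now $f$ is defined on a closed group and $f\mu=\pi$. By (P), $\mu\lambda\bar x$ satisfies the negated formulas.

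*Step 5. Condition (N).* Suppose that $g$ violates one of the given conditions (N) at scale $r$. The map $\pi$ takes the segment of $\lambda x$ to a path that exceeds $[o,xo]$ in length by at most $\varepsilon$, and it takes $H$-syllables into pieces. So the letters of $\lambda x$ account for the thin measure of $I$, up to $O(\varepsilon)$. Since the letters are short, the overlap given by $g$ contains a whole letter.

By genericity, $g$ takes an occurrence of the same letter in $\mu\lambda x'$ exactly onto this one. Hence $g=\mu(\gamma)$, where $\gamma$ belongs to a finite subset of $H*F$ determined by the prefixes of $\lambda x$ and $\lambda x'$.

We may assume that $\mu$ almost preserves the distances between $1$, $\lambda x$, $\gamma$ and $\gamma\lambda x'$ for all such $\gamma$. Then $\pi(\gamma)$ takes the ends of $I'$ to within $\eta$ of those of $I$, a contradiction.

The conditions at lower scales hold because $\mu\lambda$ agrees with $[\,\cdot\,]$ on the entries in $D$. We have satisfied all the conditions in $\widetilde{B_\sigma}$, so they can be satisfied in $B_\sigma$. This proves the Claim.

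*Step 6. The image is weakly closed.* By (L), $\iota$ identifies $T_r$ with $Y=Y_r(\iota M)$ at every scale of $M$. Density and (C0) are clear. A tuple of infinite length is almost minimal in its conjugacy class exactly when it has no common fixed point at its own scale, so (C1) holds.

For (C3), let $g$ be a match and put $J=Y\cap gY$. Suppose first that $J$ contains an arc $I$ of positive thin measure. After shortening $I$, condition (N) gives $g_0\in M$ such that $g\,\iota(g_0)^{-1}$ fixes $I$. If $I$ were periodic in $\widetilde M$, then (N) would realise its small translations in $M$, contrary to Lemma 3.1. So $g=\iota(g_0)$. The same argument applies if $g^{-1}J$ contains such an arc.

Otherwise, a dense subset of $J$ is covered by arcs of the form $Z_1\cap gZ_2$, where $Z_1,Z_2$ are pieces. Suppose that one of them is a surface. The other is then a surface or a $B$-piece. By Lemma 5.1, or by (C3) for $B$, the element $g$ conjugates two non-commuting loxodromic elements of $\iota M$ into $\iota M$. The conjugator is the unique solution of a positive formula, so $g\in\iota M$.

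In the remaining cases, (C3) for $B$ shows that either $g\in\iota M$, or the arc lies in the line of some $\iota(e)$ with $[g^{-1}\iota(e)g,\iota(e')]=1$. Here $e$ and $e'$ have periodic lines in $T_r$. If two distinct lines occur, these equations determine $g$, and again $g\in\iota M$. If only one line occurs, it contains $J$, and solving the equation in $M$ gives $g\in E(\iota e)\,\iota M$. This proves (C3).

Finally, let $e$ generate a centraliser of $M$. If $\ell(e)$ is finite, then $e$ is conjugate into $M_0$, which is fixed. Otherwise, the analysis above shows that the axis of $\iota(e)$ at scale $\ell(e)$ is not a periodic line. So $\iota(e)$ has only standard roots, and these exist already in $M$. Thus $\iota(e)$ is a generator. Since $e$ generates its centraliser modulo $n$-th powers for every standard $n$, (C2) follows. ∎

We can now prove the main result of this section.

**Theorem 7.2.** *Every weakly closed dense subgroup $K$ of a model $M$ is an elementary substructure of $(M,\mathcal S^*)$.*

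*Proof.* We show by induction on $k$, for all $M$ and $K$ at once, that the inclusion preserves $\Sigma_k$ and $\Pi_k$ formulas. The case $k=0$ is clear. For the inductive step, it suffices to show that a $\Pi_k$ formula $\varphi(\bar z)$ over $K$ with a solution in $M$ has a solution in $K$.

Put $B=\widehat K$, and take $\iota$ from Proposition 7.1. By the induction hypothesis for $\iota M\le\widetilde M$, the map $\iota$ takes the given solution to a solution in $\widetilde B$. So there is a solution in $B$. It remains to descend from $K^\sharp$ to $K$, and to repeat this finitely many times.

A solution in $K^\sharp$ involves finitely many elements of $\mathcal S^*$ and of centralisers $E$ meeting $K$. We have $\mathcal S_K\preceq\mathcal S^*$, and $E\cap K\preceq E$ by (C2). By saturation and homogeneity, there are automorphisms of $\widetilde{\mathcal S^*}$ over $\mathcal S_K$, and of each $\widetilde E$ over $E\cap K$, that move these elements into $\widetilde{\mathcal S_K}$ and $\widetilde{E\cap K}$.

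By Propositions 4.5 and 4.6, they define an automorphism over $K$ of the group $K^\sharp$ formed in $\widetilde M$. That group is closed and dense, so by the induction hypothesis the automorphism preserves $\varphi$. We obtain a solution in $\widetilde K$, and hence one in $K$. ∎

## 8. Stability

Fix an infinite cardinal $\nu=\nu^{\aleph_0}$. Let $M$ be a model which, together with its reducts, is $\nu^+$-saturated and strongly $\nu^+$-homogeneous. Let $A$ be an elementary submodel of size $\nu$, and put $B=\widehat A$.

Consider terms built from the group operations and from the operation $(e,p)\mapsto e^p$, defined when $e$ is a generator of a centraliser. The elements of $B$ are the values of such terms at elements of $A$, letters from $\mathcal A^*$, and exponents from $\mathbb Z^*$. In particular, $B$ is a union of $\nu$ internal sets.

The subgroup $B$ is malnormal. For loxodromic elements this follows from Lemma 4.4(1), and for elliptic elements from (C1) and (A2).

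Let $\mathcal E$ be a countable elementary submodel of a sufficiently large fragment of set theory, containing $M$ and $B$ as elements. Put $C=M\cap\mathcal E$. By Lemma 4.3, $C$ is weakly closed and dense.

**Proposition 8.1.** *Let $K$ be generated by $C$, $B$ and the centralisers meeting $C$. Then $K$ is closed and dense. It is obtained from $C$ by amalgamating $B$ along $B\cap C$, and by amalgamating $E$ along $E\cap C$ for one $E$ from each $C$-conjugacy class of centralisers that meet $C$ and are not conjugate into $B$.*

*Proof.* We follow the proof of Proposition 4.5. A *sheet* is a coset of $B$, or the axis of a centraliser not conjugate into $B$. In $T_r$, associate with a sheet its $B$-piece or its periodic line. Subtrees of distinct sheets do not overlap, and two distinct sheets have trivial common stabiliser.

Let $\mathcal G$ be the bipartite graph on $M/C$ and the sheets, in which $gC$ is adjacent to $gv$ when $v\in\mathcal E$. We use repeatedly that an object uniquely defined from members of $\mathcal E$ lies in $\mathcal E$. This shows that $\mathcal G$ has no cycles of length four. It also shows that a sheet whose subtree overlaps $Y_r(C)$ lies in $\mathcal E$. Together with (C3) for $C$, this gives $(*)$.

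Consider a path $\dots,v_i,\gamma_i,v_{i+1},\dots$ of one of the three kinds used before. Let $\mathcal R$ be the set of $r\ge1$ such that $\ell(e)=O(r)$ for the generators of the axes on the path, and there are points $a_i\in v_i$ with $d(a_i,a_{i+1})=O(r)$. We need the following observation.

$(**)$ If $v_i$ is a coset of $B$, then no object with trivial stabiliser in the group of $v_i$ is canonically determined both by $(v_{i-1},v_i)$ and by $(v_i,v_{i+1})$.

Indeed, translate so that $v_i=B$, $\gamma_{i-1}=C$ and $\gamma_i=xC$, with $x\in B$. The object and its image under $x^{-1}$ would both lie in $\mathcal E$. They determine $x$, so $x\in C$ and $\gamma_{i-1}=\gamma_i$.

*The set $\mathcal R$ has a least element up to a finite factor.* For $r\in\mathcal R$, the points of $v_i$ within $O(r)$ of either neighbouring sheet are at distance $O(r)$ from $a_i$. Otherwise two subtrees would overlap at a larger scale. As $r$ decreases in $\mathcal R$, these sets form a nested family. If each family has a common point, these points realise a least element of $\mathcal R$.

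Suppose that the family on $v_i$ has no common point. Then, for either neighbour $v$, the set $\mathcal R$ consists exactly of the $r$ for which $v_i$ and $v$ have points within $O(r)$ of each other. So the family is determined by either pair. Sheets are unions of at most $\nu$ internal sets, so $\mathcal R$ has coinitiality at most $\nu$.

By saturation, the family cannot lie along an axis, so $v_i$ is a coset of $B$. If $u\ne1$ stabilised the family, then the family would lie along $\mathrm{Ax}\,u$ by (A2). Saturation, (C1) and fullness would again provide a common point. This contradicts $(**)$.

Let $r$ be the least element. If an axis $v_i$ had $\ell(e)\asymp r$, then $\gamma_{i-1}$ and $\gamma_i$ would both have points within $O(r)$ of $a_i$, by elementarity of $\mathcal E$. As in Proposition 4.5, this gives $\ell(e)\ll r$. So all axes on the path have periodic lines. The scale $r$ is infinite, except for paths of the second kind with $g\in M_0$, which we can ignore.

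Form the path in $T_r$ as before, using the subtrees of the sheets. If a bridge is non-degenerate, its two sheets are at distance $\asymp r$. By elementarity, the bridge then lies in the subtree of $\gamma_i$. So $(*)$ shows that the path does not backtrack.

*The path is not a point.* Suppose that it is a point $p$. By minimality of $r$, some $v_i$ has no element representing $p$. This $v_i$ is a coset of $B$, and $p$ has trivial stabiliser in its group. Both neighbours of $v_i$ are at distance $\asymp r$ from it, and $p$ is the only common point of the subtrees of either pair. This contradicts $(**)$.

The remaining conclusions follow exactly as in Proposition 4.5. ∎

**Theorem 8.2.** *Let $G$ be a torsion-free group acting acylindrically on a hyperbolic Cayley graph $\mathrm{Cay}(G,\mathcal A)$, and let $\mathcal S$ be a structure on $\mathcal A$. If $\mathcal S$ is stable, then so is $(G,\mathcal S)$.*

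*Proof.* If the Cayley graph is bounded, then $G$ is interpretable in $\mathcal S$. If the action is unbounded and elementary, then $G\cong\mathbb Z$ and $\mathcal A$ is finite. We may therefore assume that the action is non-elementary and, since stability is a property of individual formulas, that the language is countable. It suffices to show that there are at most $\nu$ types over $A$.

Let $\theta$ be an automorphism of $\mathcal S^*$ over $\mathcal S_A$, and let $\eta$ be an automorphism of $(\mathbb Z^*,+)$ fixing the integers of $A$. They extend to an automorphism $\psi$ of $B$ over $A$ such that $\psi(e^p)=\psi(e)^{\eta(p)}$ for all generators $e$ of centralisers.

This follows from Propositions 4.5 and 4.6, by induction along $A^\sharp,A^{\sharp\sharp},\dots$. The covering statements in those propositions show that a centraliser which meets one of these groups is either contained in it, or meets it in the standard powers of a generator. So the prescription is consistent at every stage.

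By Theorem 7.2, $\psi$ preserves types. In particular, the sorts of $\mathcal S$ contribute at most $\nu$ types over $A$.

For $c\in M$, choose $\mathcal E$ containing $c$, enumerate $C$, and record the following data:

1. the multiplication table of $C$, with $c$, $B\cap C$, and the centralisers in Proposition 8.1 and their generators marked;
2. for each element of $B\cap C$, a term with coefficients in $A$ that represents it;
3. the type over $\mathcal S_A$ of the countably many letters in these terms;
4. the type in $(\mathbb Z^*,+)$, over the integers of $A$, of the exponents in these terms and in the marked centralisers.

Both $\mathcal S$ and $(\mathbb Z,+)$ are stable, so there are at most $\nu^{\aleph_0}=\nu$ possibilities.

Suppose that $c_1$ and $c_2$ have the same data. Choose $\theta$ and $\eta$ matching the letters and the exponents. The isomorphism $C_1\to C_2$ agrees with $\psi$ on $B\cap C_1$, and it extends by $\eta$ to the marked centralisers. By Proposition 8.1, these maps define an isomorphism $K_1\to K_2$ over $A$ that takes $c_1$ to $c_2$. Both groups are elementary by Theorem 7.2. Hence $c_1$ and $c_2$ have the same type over $A$. ∎

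**Corollary 8.3.** *A graph product of finitely many torsion-free stable groups is stable. In particular, every finitely generated partially commutative group is stable.*

*Proof.* We show that the structure consisting of all canonical parabolic subgroups and their inclusions is stable. The disjoint union of the vertex groups is stable. Add the remaining subgroups $G_U$ one at a time, in order of increasing $|U|$.

At each step, let $\mathcal A$ be the union of the proper canonical parabolic subgroups of $G_U$. It is interpretable in the structure $\mathcal S$ built so far, and we add it as a sort. By Lemma 2.1, $\mathcal S$ is then a structure on $\mathcal A$. The group $G_U$ is torsion-free, so Section 2 and Theorem 8.2 show that $(G_U,\mathcal S)$ is stable. ∎

**Corollary 8.4.** *A torsion-free group which is hyperbolic relative to finitely many stable subgroups is stable.*

*Proof.* Let $\mathcal A$ be the union of a finite symmetric relative generating set and the peripheral subgroups. The Cayley graph is hyperbolic, and the action is acylindrical [O2, Proposition 5.2].

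By [O1], a relation of length $n$ has a van Kampen diagram with boundedly many non-peripheral cells, in which every edge lies on the boundary or on one of these cells. So the relation $a_1\cdots a_n=1$ is definable in the disjoint union of the peripheral subgroups, with finitely many constants added. This structure is stable, and Theorem 8.2 applies. ∎

## References

[AF] S. André, J. Fruchter, *Formal solutions and the first-order theory of acylindrically hyperbolic groups*, J. London Math. Soc. 105 (2022).

[BR] D. Berlyne, J. Russell, *Hierarchical hyperbolicity of graph products*, Groups Geom. Dyn. 16 (2022).

[Bo] B. Bowditch, *Tight geodesics in the curve complex*, Invent. Math. 171 (2008).

[CK] M. Casals-Ruiz, I. Kazachkov, *Group actions on real cubings and limit groups over partially commutative groups*, arXiv:1110.0174.

[CKN] M. Casals-Ruiz, I. Kazachkov, J. de la Nuez González, *On the elementary theory of graph products of groups*, arXiv:2106.03782.

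[DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).

[DP] T. Delzant, L. Potyagailo, *Accessibilité hiérarchique des groupes de présentation finie*, Topology 40 (2001).

[DM] V. Diekert, A. Muscholl, *Solvability of equations in graph groups is decidable*, Internat. J. Algebra Comput. 16 (2006).

[EGPS] V. Erlandsson, M. Gendulphe, I. Pasquinelli, J. Souto, *Mapping class group orbit closures for non-orientable surfaces*, Geom. Funct. Anal. 33 (2023).

[GLP] D. Gaboriau, G. Levitt, F. Paulin, *Pseudogroups of isometries of $\mathbb R$ and Rips' theorem on free actions on $\mathbb R$-trees*, Israel J. Math. 87 (1994).

[GH] D. Groves, M. Hull, *Homomorphisms to acylindrically hyperbolic groups I*, Trans. Amer. Math. Soc. 372 (2019).

[G1] V. Guirardel, *Approximations of stable actions on $\mathbb R$-trees*, Comment. Math. Helv. 73 (1998).

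[G2] V. Guirardel, *Actions of finitely generated groups on $\mathbb R$-trees*, Ann. Inst. Fourier 58 (2008).

[H] C. Horbez, *The boundary of the outer space of a free product*, Israel J. Math. 221 (2017).

[KM] O. Kharlampovich, A. Myasnikov, *Elementary theory of free non-abelian groups*, J. Algebra 302 (2006).

[LP] G. Levitt, F. Paulin, *Geometric group actions on trees*, Amer. J. Math. 119 (1997).

[MR] A. Myasnikov, V. Remeslennikov, *Exponential groups 2*, Internat. J. Algebra Comput. 6 (1996).

[O1] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).

[O2] D. Osin, *Acylindrically hyperbolic groups*, Trans. Amer. Math. Soc. 368 (2016).

[P] F. Paulin, *The Gromov topology on $\mathbb R$-trees*, Topology Appl. 32 (1989).

[RS] E. Rips, Z. Sela, *Structure and rigidity in hyperbolic groups I*, Geom. Funct. Anal. 4 (1994).

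[S1] Z. Sela, *Diophantine geometry over groups VI: the elementary theory of a free group*, Geom. Funct. Anal. 16 (2006).

[S2] Z. Sela, *Diophantine geometry over groups VIII: stability*, Ann. of Math. 177 (2013).

[S3] Z. Sela, *Diophantine geometry over groups X: the elementary theory of free products of groups*, arXiv:1012.0044.
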